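\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\let\eps\varepsilon
\def\Pr{\mathbf P}
\def\Exp{\mathbf E}
\def\RG{\mathbb G}
\def\cV{\mathcal V}\def\cE{\mathcal E}\def\cC{\mathcal C}
\def\cS{\mathcal S}\def\cX{\mathcal X}
\def\dd{\mathsf d}
\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dfc}{def}

\title{Independent sets in sparse inhomogeneous random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $W$ be a graphon with positive essential infimum. Dole\v zal, Hladk\'y and M\'ath\'e found the clique number of the dense random graph $\RG(n,W)$ and asked about the independence number of its sparse counterpart. We treat the regime of bounded average degree. For every fixed $d\ge d_0(W)$, the independence ratio of $\RG(n,\frac dnW)$ converges, and we determine the limit exactly: it is the largest size of a solution of the survey propagation equation that has nonnegative complexity. We assume neither continuity nor positive semidefiniteness of $W$. In particular, the formula covers disassortative stochastic block models, where the bound given by the interpolation method is false.
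\end{abstract}
\maketitle

\section{Introduction}
Write $\alpha(G)$ for the largest order of an independent set in a graph $G$. For the Erd\H os--R\'enyi graph $\RG(n,p)$ with constant $p$, this parameter was found by Matula~\cite{Mat} and by Grimmett and McDiarmid~\cite{GM}. The problem is much harder when $p=d/n$ with $d$ constant. Frieze~\cite{Fri} showed that the independence ratio $\alpha/n$ is then $(2+o_d(1))\frac{\log d}{d}$, and Bayati, Gamarnik and Tetali~\cite{BGT} showed that it converges for each $d$. Counting independent sets does not reveal the limit, because large independent sets come in exponentially big clusters. The cavity method of statistical physics counts the clusters instead, and predicts the limit by the so-called one-step replica symmetry breaking formula~\cite{MP,Zhou}. Ding, Sly and Sun~\cite{DSS} proved this prediction for random regular graphs of large degree.

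Our subject is the inhomogeneous version of the problem. A \emph{graphon} is a symmetric measurable function $W:\Omega^2\to[0,1]$, where $(\Omega,\nu)$ is a standard probability space. In the random graph $\RG(n,W)$, the vertices $1,\dots,n$ receive independent \emph{types} $x_1,\dots,x_n$ with law $\nu$, and then each pair $uv$ becomes an edge independently with probability $W(x_u,x_v)$. Dole\v zal, Hladk\'y and M\'ath\'e~\cite{DHM} proved that if $W$ has positive essential infimum, then the clique number of $\RG(n,W)$ divided by $\log n$ converges to an explicit constant, possibly infinite. They closed by asking for the independence number of $\RG(n,p_nW)$ when $p_n\to0$, and noted that $p_n=C/n$ appears to need statistical physics even in the homogeneous case. We settle this regime for all large $C$ and for the same class of graphons.

The following example shows what is new in the inhomogeneous setting.

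\begin{example}\label{ex}
Split $\Omega$ into two halves. Let $W=a$ inside the halves and $W=b$ between them, where $0<a<b$. Locally, $\RG(n,\frac dnW)$ looks exactly like the Erd\H os--R\'enyi graph of average degree $(a+b)d/2$, whose independence ratio is $(\frac{4}{a+b}+o_d(1))\frac{\log d}d$. But one half alone contains an independent set of density $(\frac2a+o_d(1))\frac{\log d}{d}$, which is more.

On distributions that ignore the types, the cavity functionals of the two models coincide. So the principle that every trial distribution gives an upper bound, which underlies the homogeneous theory, fails here. The cavity equation can have several solutions, and one has to decide which of them describes the graph.
\end{example}

\subsection{Related literature}
The model $\RG(n,\frac dnW)$ is that of Bollob\'as, Janson and Riordan~\cite{BJR}. Work following~\cite{DHM} includes McKinley's study of superlogarithmic cliques~\cite{McK} and the determination of the chromatic number of block models~\cite{MPST,IK}. All of it concerns growing degrees.

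For bounded degrees, the main rigorous tool is the interpolation method~\cite{FL,PT,BGT,LO}. It has recently been complemented by matching lower bounds, which prove the M\'ezard--Parisi formula for classes of diluted spin glasses; see~\cite{OAI} and also~\cite{Pan}. That formula is an infimum over hierarchies of unbounded depth. The interpolation behind it needs a convexity hypothesis, which for our problem amounts to $W$ being positive semidefinite. Perkins and Wang~\cite{PW} discuss the breakdown of the method for independent sets in bipartite random graphs. Non-convex Gaussian spin glasses with several species have recently been solved~\cite{CIM,BM}, but those results do not apply to graphs of bounded degree.

\section{Our contribution}
For finite measures $\mu,\mu'\ll\nu$ put $Q(\mu,\mu')=\iint W\,\dd\mu\,\dd\mu'$ and $Q(\mu)=Q(\mu,\mu)$. A \emph{normalised kernel} is a bounded symmetric measurable function $W$ with positive essential infimum such that the infimum of $Q(\mu)$ over probability measures $\mu\ll\nu$ equals $1$. Every graphon with positive essential infimum is a constant multiple of a normalised kernel, and the constant can be absorbed into $d$.

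For a finite measure $\zeta$ on $[0,1]$, let $P_\zeta=\prod_i(1-m_i)$, where $(m_i)$ is a Poisson process with intensity $\zeta$. For $\lambda>1$, let
\[
T_\lambda\zeta\ \text{ be the law of }\ \frac{\lambda P_\zeta}{1+(\lambda-1)P_\zeta}\;.
\]
A \emph{survey} is a measurable family $\pi=(\pi_x)_{x\in\Omega}$ of probability measures on $[0,1]$. It defines the measures $\zeta[\pi]_x=d\int W(x,x')\pi_{x'}\,\dd\nu(x')$.

\begin{definition}\label{def:sol}
A pair $(\pi,\lambda)$ is a \emph{solution} if $d^{1/2}\le\lambda\le d^{6/5}$ and, with $\zeta=\zeta[\pi]$, almost every $x$ satisfies
\begin{equation}\label{eq:SP}
\pi_x=T_\lambda\zeta_x\qquad\text{and}\qquad \Exp\big[(\lambda P_{\zeta_x})^2\big]\le d^{-3/2}\;.
\end{equation}
\end{definition}

The equation in~\eqref{eq:SP} is the survey propagation equation. The inequality and the range of $\lambda$ only specify a generous region in which it is to be solved.

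Let $x,x'$ be independent with law $\nu$. Given them, let $m\sim\pi_x$ and $m'\sim\pi_{x'}$ be independent. With $c=1-1/\lambda$, put
\begin{gather*}
\cV(\lambda,\zeta)=\Exp\log\big(1+(\lambda-1)P_{\zeta_x}\big)\;,\\
\cE=-d\,\Exp\big[W(x,x')\log(1-cmm')\big]\;,\qquad
\cC=\frac d{2\lambda}\,\Exp\Big[W(x,x')\frac{mm'}{1-cmm'}\Big]\;.
\end{gather*}
The \emph{size} and the \emph{complexity} of the solution are
\[
\cS=\Exp m+\cC\qquad\text{and}\qquad\Sigma=\cV(\lambda,\zeta)+\tfrac12\cE-\cS\log\lambda\;.
\]

\begin{theorem}\label{thm:main}
For every normalised kernel $W$ there is $d_0$ such that for every $d\ge d_0$,
\[
\frac{\alpha\big(\RG(n,\frac dnW)\big)}n\ \longrightarrow\ \max\big\{\cS(\pi,\lambda):\ (\pi,\lambda)\text{ is a solution with }\Sigma(\pi,\lambda)\ge0\big\}
\]
in probability as $n\to\infty$. In particular, the maximum exists.
\end{theorem}

For a stochastic block model with $k$ blocks and positive entries, \eqref{eq:SP} is a system of $k$ distributional equations on $[0,1]$. By complementation, the theorem also gives the clique number of $\RG(n,1-\frac dnW)$.

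\subsection{Where the formula comes from}
Choose a cluster of large independent sets with probability proportional to $\lambda$ raised to the order of its largest members. Call a vertex \emph{frozen} if it lies in all these members. Then $\pi_x$ describes the probability that a vertex of type $x$ is frozen. A new vertex should be frozen exactly when none of its neighbours is, and then it multiplies the weight of the cluster by $\lambda$. If the neighbours behave independently, this gives~\eqref{eq:SP}. A solution should then account for $e^{n\Sigma}$ clusters with members of order $n\cS$.

For the upper bound, we show that the largest independent sets of the graph produce a solution. The heuristic picture is valid only when the weight is spread over many clusters. We enforce this by using a concave, rather than linear, function of the order in the exponent.

For the lower bound, we must show that a prescribed solution is realised, although it competes with others. We start from an edgeless graph whose vertices are blocked at random according to that solution, and gradually trade the blocking for edges. We cannot tell which solution describes the intermediate systems. However, if vertices are discarded at the right rate during the process, then the prescribed solution is the \emph{least} favourable possibility at every step (Proposition~\ref{prop:compare}). This inequality replaces the convexity of $W$.

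Several ingredients are borrowed. The gap in the overlaps of large independent sets is from~\cite{CE,GS}. Its combination with a cavity contraction follows Talagrand's treatment of the $p$-spin model~\cite{Tal}. Lemmas~\ref{lem:add} and~\ref{lem:RS} correspond to the two stability conditions known in physics~\cite{MPR}. Computing a free energy by increments is the scheme of~\cite{ASS}, and the random blocking is the cavity field of~\cite{FL}. For other non-convex models, limits were represented by critical points in~\cite{CM}, and convexity of a decoupled system was used to select the right one in~\cite{CMX}.

\section{Preliminaries}
\subsection{Notation}
Fix a normalised kernel $W$ and constants $0<w\le1\le M$ with $w\le W\le M$. We choose
\[
1/d\ll\eps_0\ll\eps\ll\eta\ll\rho\ll w/M\;,
\]
each sufficiently small in terms of those to its right; $d$ is also large in terms of $W$. The letter $C$ denotes constants that depend only on $w$ and $M$. We write
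\[
\ell=\log d\;,\qquad L=\ell^2/d\;,\qquad K=n\ell/d\;.
\]
For a measure $\mu$, let $|\mu|$ be its mass and let $W\mu(x)=\int W(x,\cdot)\,\dd\mu$. From $\binom nk\le(en/k)^k$ we get
\begin{equation}\label{eq:binom}
\binom n{aK}\le\exp\big((a+\ell^{-2})Ln\big)\;.
\end{equation}

We join $u$ and $v$ by a Poisson number of edges with mean $dW(x_u,x_v)/n$. This changes $\Exp\alpha$ by $O(1)$. By vertex exposure, $\alpha$ is within $o(n)$ of its mean a.a.s., so it suffices to study $\Exp\alpha/n$. Replacing $W$ by $W'$ changes this ratio by at most $d\|W-W'\|_1$.

Let $W_1,W_2,\dots$ be the conditional expectations of $W$ along a refining sequence of finite partitions that generates the $\sigma$-algebra. Then $W_i\to W$ in $L^1$. We also regard $W_i$ as a kernel on a finite set. Both $W$ and the $W_i$ satisfy
\begin{equation}\label{eq:kernel}
w\le W\le M\;,\qquad Q(\mu)\ge|\mu|^2\ \text{ for all }\mu\ll\nu\;.
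\end{equation}
Apply this to $\mu+h\mu'$, where $h>0$ and $\mu'$ is $\nu$ conditioned on an arbitrary set of positive measure. We obtain
\begin{equation}\label{eq:pot}
W\mu\ge|\mu|-\frac{Q(\mu)-|\mu|^2}{2h}-\frac{Mh}2\quad\text{almost everywhere.}
\end{equation}

\subsection{The first order}
\begin{lemma}\label{lem:first}
All limit points of $\Exp\alpha/n$ lie between $(2-\eps_0)\ell/d$ and $(2+\eps_0)\ell/d$.
\end{lemma}
\begin{proof}
For $W_i$, a set of order $aK$ is independent with probability at most $\exp(-a^2Ln/2+O(1))$. With~\eqref{eq:binom} this gives the upper bound for each $W_i$, and hence for $W$.

For the lower bound we combine the weighted second moment of~\cite{DHM} with concentration, as in~\cite{Fri}. Let $\beta\ll\eps_0$. Take a probability measure $\mu$ with density bounded by some $B$ and with $Q(\mu)\le1+\beta^4$. By~\eqref{eq:pot}, $W\mu\ge1-M\beta^2$, so $\mu\{W\mu>1+\beta\}\le2M\beta$. Conditioning on the complement of this set gives a probability measure $\mu'$ with density at most $2B$ and with $W\mu'\le1+C\beta$ $\mu'$-almost everywhere. By rejection sampling, we a.a.s.\ find $n'=\lfloor n/3B\rfloor$ vertices with independent types of law $\mu'$.

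Let $k=\lfloor(2-\eps_0/2)K\rfloor$. Let $\mathcal A$ consist of the $k$-sets $I$ of these vertices in which each $u\in I$ has $\sum_{v\in I\setminus\{u\}}W(x_u,x_v)\le(1+2C\beta)k$. By Hoeffding's inequality, a.a.s.\ $|\mathcal A|\ge\frac12\binom{n'}k$. Fix such types, and let $Y_I$ be the indicator that $I$ is independent, divided by its mean. For $I,J\in\mathcal A$ we have $\Exp Y_IY_J\le d^{(1-\beta)|I\cap J|}$. The hypergeometric moment generating function is at most the binomial one, so $Y=\sum_{I\in\mathcal A}Y_I$ satisfies
\[
\Pr[\alpha\ge k]\ge\frac{(\Exp Y)^2}{\Exp Y^2}\ge\tfrac14\exp\big(-k^2d^{1-\beta}/n'\big)\ge\tfrac14\exp(-\beta^2k/8)\;.
\]
Under vertex exposure, $\alpha$ is $1$-Lipschitz, and $k$ coordinates certify that $\alpha\ge k$. Talagrand's inequality~\cite[Section~7.7]{AS} therefore gives
\[
\Pr[\alpha\le(1-\beta)k]\cdot\Pr[\alpha\ge k]\le\exp(-\beta^2k/4)\;.
\]
Thus a.a.s.\ $\alpha>(1-\beta)k$.
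\end{proof}

\section{Comparing solutions}\label{sec:sol}
We need a more general equation. A measurable family $\xi=(\xi_x)$ of measures on $[0,1]$, each of mass at most $Md$, is a \emph{field} if for almost all $x$,
\begin{equation}\label{eq:field}
\psi(x):=\ell^{-1}\!\int m\,\dd\xi_x\in[2-\eps,3M]\qquad\text{and}\qquad\int m^2\,\dd\xi_x\le1\;.
\end{equation}
For $t\in[0,1]$, a \emph{$(t,\xi)$-solution} is defined as in Definition~\ref{def:sol}, but with $\zeta=(1-t)\xi+t\zeta[\pi]$. For it we put
\[
\cS=\Exp m+t\cC\;,\quad\Sigma=\cV(\lambda,\zeta)+\tfrac t2\cE-\cS\log\lambda\;,\quad
\cX=-\Exp\!\int\log(1-cmm')\,\dd\xi_x(m')\;.
\]
For $t=1$ this gives the earlier notions.

\subsection{Basic properties}
Write $X=\lambda P_{\zeta_x}$ and $U(x)=\Exp X=\lambda\exp(-\int m\,\dd\zeta_x)$. Then $\pi_x$ is the law of $X/(1+cX)\le X$. By~\eqref{eq:SP} we have $U\le d^{-3/4}$ and $\int m^2\,\dd\zeta_x\le1$. Since $(1-m)^k\le1-km+\binom k2m^2$, it follows that
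\begin{equation}\label{eq:mom}
\Exp X^k\le e^{\binom k2}U^k\;,\qquad U-3U^2\le\int m\,\dd\pi_x\le U\;.
\end{equation}
Split according to whether $X\le\frac12$, and use~\eqref{eq:mom} with $k=7$. This gives
\begin{equation}\label{eq:sing}
\int\frac{m^j}{(1-c'm)^3}\,\dd\pi_x\le CU^j\qquad\text{for }j\in\{1,2\}\text{ and }0\le c'\le1-d^{-6/5}\;.
\end{equation}

\begin{lemma}\label{lem:compact}
Let $W^j\to W$ in $L^1$ with $0\le W^j\le M$, let $t_j\to t$, and let the fields $\xi^j$ converge weakly to $\xi$ at almost every $x$. Any sequence of $(t_j,\xi^j)$-solutions for $W^j$ has a subsequence along which $\lambda,\cS,\Sigma,\cE,\cX$ converge to their values at a $(t,\xi)$-solution for $W$.
\end{lemma}
\begin{proof}
Pass to a subsequence along which $\lambda_j$ converges, $W^j(x,\cdot)\to W(x,\cdot)$ in $L^1$ for almost all $x$, and each moment of $\pi^j_x$ converges weak* as a function of $x$. Then all moments of $\zeta^j_x$ converge for almost all $x$. The map $(\lambda,\zeta)\mapsto T_\lambda\zeta$ is weakly continuous, so $\pi^j_x$ converges for almost all $x$. The rest is dominated convergence.
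\end{proof}

For the remainder of this section, fix a solution $(\pi^*,\lambda^*)$ with
\begin{equation}\label{eq:star}
\Sigma^*\ge0\qquad\text{and}\qquad\cS^*\ge(2-\eps_0)\ell/d\;.
\end{equation}
Stars mark the quantities that belong to it. Put $\xi=\zeta[\pi^*]$, $y^*=\log\lambda^*$, $p^*=\iint m\,\dd\pi^*_x\,\dd\nu$, and
\[
s^*(t)=p^*+t\cC^*\;,\qquad R(t)=\cV(\lambda^*,\xi)+\tfrac t2\cE^*-y^*s^*(t)\;.
\]
These are the size and the complexity of $(\pi^*,\lambda^*)$ viewed as a $(t,\xi)$-solution. The function $R$ is affine with slope $R'=\frac12\cE^*-y^*\cC^*$.

\begin{lemma}\label{lem:star}
The family $\xi$ is a field. For all $t\in[0,1]$ we have $|s^*(t)d/\ell-2|\le\eps/2$ and $R(t)\ge-(2+\eps)(1-t)L$.
\end{lemma}
\begin{proof}
Let $\mu$ have density $\frac d\ell\int m\,\dd\pi_x^*$, and let $a=|\mu|$. Then $\psi=W\mu$. From $p^*\le\lambda^*d^{-wa}$ we get $a\le3/w$. Now~\eqref{eq:mom} and~\eqref{eq:sing} give
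\[
\cC^*\le Cd^{-1/2}L\;,\qquad\cV(\lambda^*,\xi)\le C\ell/d\;,\qquad\cE^*=(Q(\mu)+o_d(1))L\;.
\]
So~\eqref{eq:star} implies $a\ge2-2\eps_0$ and $2ay^*/\ell\le Q(\mu)+o_d(1)$. On the other hand, $\ell\psi=y^*-\log U^*\le y^*-\log\int m\,\dd\pi^*_x$. By Jensen's inequality,
\[
LQ(\mu)\le p^*(y^*-\log p^*)\le La(y^*/\ell+1)\;.
\]
These bounds give $y^*/\ell\le1+o_d(1)$, and then $a^2\le Q(\mu)\le2a+o_d(1)$. Hence $|a-2|$ and $Q(\mu)-a^2$ are at most $C\eps_0$. By~\eqref{eq:pot}, $\psi\ge2-C\sqrt{\eps_0}$. All the assertions follow, the last one because $R(t)=\Sigma^*-(1-t)R'$.
\end{proof}

\subsection{The comparison inequality}
For a $(t,\xi)$-solution $(\pi,\lambda)$, put
\[
\Theta=\tfrac12\cE-\cX+\cC^*\log\lambda\;.
\]
At $(\pi^*,\lambda^*)$ we have $\cX=\cE^*$, and so $\Theta=-R'$.

\begin{proposition}\label{prop:compare}
Every $(t,\xi)$-solution $(\pi,\lambda)$ of size $s^*(t)$ satisfies $\Sigma+t\Theta\le R(0)$. Equality holds only for $(\pi,\lambda)=(\pi^*,\lambda^*)$.
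\end{proposition}
\begin{proof}
Let $y=\log\lambda$, $\dot y=y^*-y$ and $\dot\zeta=\xi-\zeta=t(\zeta[\pi^*]-\zeta[\pi])$. Consider the segment $(y+\theta\dot y,\zeta+\theta\dot\zeta)$, $\theta\in[0,1]$. Let $V(\theta)$, $X_\theta$, $c_\theta$, $U_\theta$ be the values of $\cV$, $X$, $c$, $U$ along it.

Adding a point $m'$ to the Poisson process multiplies $1+cX$ by $1-cmm'$, where $m=X/(1+cX)$. Hence $V'(0)=\dot y\,\Exp m+t(\cE-\cX)$. The assumption on the size says that $\Exp m-p^*=t(\cC^*-\cC)$. Substituting, we get
\begin{equation}\label{eq:breg}
R(0)-\Sigma-t\Theta=\int_0^1(1-\theta)V''(\theta)\,\dd\theta+t\dot y(\cC^*-\cC)\;.
\end{equation}
The function $\cV$ need not be convex in all directions. We show that the equation restricts the direction of our segment enough to make~\eqref{eq:breg} nonnegative.

The function $\log U_\theta(x)$ is affine in $\theta$, with slope $\dot a(x)=\dot y-\int m\,\dd\dot\zeta_x$. So for all $\theta$ we have $U_\theta\le d^{-3/4}$ and $\int U_\theta\,\dd\nu\le6\ell/d$, and~\eqref{eq:mom} holds. For a signed measure on $[0,1]$, let $\|\cdot\|_*$ be its largest integral against a function $f$ with $f(0)=f'(0)=0$ and $|f''|\le1$. Put
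\[
D=\tfrac d\ell\|U_1-U_0\|_1\;,\qquad z=\operatorname*{ess\,sup}_x\|\dot\zeta_x\|_*\;,\qquad e(x)=|\dot a(x)|+z+d^{-1/4}|\dot y|\;.
\]

\emph{Step 1: derivatives.} Fix $x$. Differentiating the Poisson expectation gives $\frac{\dd}{\dd\theta}\Exp h(X_\theta,c_\theta)=\Exp(\mathcal Dh)(X_\theta,c_\theta)$, where
\[
\mathcal Dh=\dot aXh_X+\dot y(1-c)h_c+\int\big[h((1-m)X,c)-h+mXh_X\big]\,\dd\dot\zeta_x(m)\;.
\]
As a function of $m$, the bracket vanishes to second order at $0$ and has second derivative $X^2h_{XX}((1-m)X,c)$.

Suppose that $h$ is smooth, vanishes to second order at $X=0$, and has partial derivatives of polynomial growth. Then the three terms of $\mathcal Dh$ are $\dot a$, $\dot y(1-c)$ and $z$ times functions of the same kind, with bounds that depend only on $h$. Since $1-c_\theta\le d^{-1/2}$, the moment bounds~\eqref{eq:mom} yield
\begin{equation}\label{eq:der}
\Big|\frac{\dd^j}{\dd\theta^j}\Exp h(X_\theta,c_\theta)\Big|\le C_hU_\theta(x)^2e(x)^j\qquad(j=1,2)\;.
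\end{equation}
For $j=1$, only bounds on $h_{XX}$ and $h_c/X^2$ are used. So that case holds uniformly for $h=f(X/(1+cX))$, with $f$ as in the definition of $\|\cdot\|_*$.

\emph{Step 2: all differences are controlled by $D$.} Let $J=\int_0^1\int U_\theta^2e\,\dd\nu\,\dd\theta$. By~\eqref{eq:der},
\begin{equation}\label{eq:diff}
\int\|\pi^*_x-\pi_x\|_*\,\dd\nu\le CJ\;,\qquad\int\Big|\int m\,\dd(\pi_x^*-\pi_x)\Big|\,\dd\nu\le\tfrac\ell dD+CJ\;.
\end{equation}
Thus $z\le CdJ$. Since $\int_0^1U_\theta|\dot a|\,\dd\theta=|U_1-U_0|$, we also have $J\le d^{-3/4}\frac\ell d(D+6z+6|\dot y|)$. Together these give $J\le d^{-2/3}\frac\ell d(D+|\dot y|)$. By~\eqref{eq:diff} again,
\[
|\dot y-\dot a(x)|\le C\ell\big(D+d^{-2/3}|\dot y|\big)\quad\text{almost everywhere.}
\]
Suppose that $D\le\frac12$. As $\int U_1\,\dd\nu\ge\ell/d$, we have $|U_1-U_0|\le DU_1$ on a set of positive measure, and there $|\dot a|\le2D$. If instead $D>\frac12$, we use $|\dot y|\le\ell$. In both cases
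\begin{equation}\label{eq:control}
|\dot y|\le C\ell D\;,\qquad J\le\tfrac\ell dD\;,\qquad z\le D\;.
\end{equation}

\emph{Step 3: the main term.} Write $\log(1+cX)=cX+h(X,c)$ and apply~\eqref{eq:der} to $h$. Since $(c_\theta U_\theta)''=U_\theta\big(c_\theta\dot a^2+(1-c_\theta)(2\dot a\dot y-\dot y^2)\big)$, we obtain
\[
V''(\theta)\ge\int U_\theta\Big(\tfrac12\dot a^2-Cd^{-1/2}(z^2+\dot y^2)\Big)\,\dd\nu\;.
\]
Moreover,
\[
\int_0^1(1-\theta)U_\theta\dot a^2\,\dd\theta=U_1-U_0-U_0\log\frac{U_1}{U_0}\ge\big(\sqrt{U_1}-\sqrt{U_0}\big)^2\;.
\]
By the Cauchy--Schwarz inequality, the integral of the right-hand side is at least $\frac\ell dD^2/24$. With~\eqref{eq:control}, the first term of~\eqref{eq:breg} is at least $\frac\ell dD^2/50$.

\emph{Step 4: the remaining term.} The integrand of $\cC$ is $k=mm'/(\lambda(1-cmm'))$. It satisfies $|\partial_yk|\le k$ and $|\partial_mk|+|\partial_m^2k|\le3d^{-1/2}m'(1-cm')^{-3}$. Change $\lambda$ and the two surveys one at a time, using~\eqref{eq:sing}, \eqref{eq:diff} and~\eqref{eq:control}. This gives $|\cC^*-\cC|\le C\ell^2d^{-1/2}\frac\ell dD$.

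Therefore~\eqref{eq:breg} is at least $\frac\ell dD^2/100$. If $D=0$, then~\eqref{eq:control} and~\eqref{eq:diff} show that $\lambda=\lambda^*$ and that $\pi_x$ and $\pi_x^*$ have the same moments.
\end{proof}

\section{Tools for the proof of Theorem~\ref{thm:main}: clusters}\label{sec:clusters}
In this section and the next, $\Omega$ is finite, $W$ is any kernel satisfying~\eqref{eq:kernel}, and $\xi$ is any field. Fix $0<\delta\le\eps\ell/d$ and a smooth concave function $g$ with
\[
g(0)=0\;,\qquad g'=6\ell/5\text{ on }(-\infty,-\delta]\;,\qquad g'=\ell/2\text{ on }[\delta,\infty)\;.
\]

\subsection{The system}
The parameters are $n$, a number $t\in[0,1]$, a target size $s$ with $|sd/\ell-2|\le\eps$, and a number $A\ge1$. Let $G$ be the random graph with edge intensities $tdW/n$. Each vertex $v$ carries an independent Poisson process of \emph{traps} with intensity $(1-t)\xi_{x_v}$. A trap with mark $m$ is \emph{active} with probability $m$, independently of the others. Let $P(\omega)$ be the probability, given the traps, that $\omega$ is the set of active ones. A vertex with an active trap is \emph{blocked}, and $H_\omega$ is $G$ without the blocked vertices.

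Put $r=K/(100M)$. An independent set $I$ of a graph is a \emph{peak} if no larger independent set $J$ has $|I\setminus J|\le r$. The peak \emph{generates} the family of independent sets $J$ with $|J|=|I|$ and $|I\setminus J|\le r$. Such families are \emph{clusters}. For a cluster $\gamma$, let $\|\gamma\|$ be the common order of its members, and let $F=F(\gamma)$ be their intersection. We write $\sigma_u=\mathbf 1_{u\in F}$. Let $q_0=\|\gamma\|/n$, and for $x\in\Omega$ let $nq_x$ be the number of vertices of type $x$ in $F$.

A \emph{state} is a pair $(\omega,\gamma)$, where $\gamma$ is a cluster of $H_\omega$. Its weight is
\[
P(\omega)\exp\big(ng(q_0-s)+\tau\cdot q\big)\;,
\]
where $\tau$ is uniform in $[0,A]^{\Omega\cup\{0\}}$ and independent of everything else. We add a dummy state with $F=\emptyset$, $q=0$ and weight
\[
Z_0=\exp\big(-(2(1-t)+\eta)Ln\big)\;.
\]
Let $Z$ be the total weight and $\Phi_n(t,s)=\Exp\log Z$. The bracket $\la\cdot\ra$ averages over one or more independent states chosen proportionally to their weights; $\Var$ and $\Cov$ refer to this average. Probabilities of events that involve states refer to $\Exp\la\cdot\ra$.

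The only purpose of $\tau$ is the following. We have $\partial\la q_x\ra/\partial\tau_x=\Var(q_x)$, and so
\begin{equation}\label{eq:thermal}
\Exp\Var(q_x)\le2/A\qquad\text{for all }x\in\Omega\cup\{0\}\;.
\end{equation}
In these two sections, $o(1)$ denotes a quantity that tends to zero when first $n\to\infty$ and then $A\to\infty$, uniformly in $t$ and $s$. For random quantities the convergence is in probability. Implicit constants may depend on $d$, $\Omega$ and $\delta$.

A \emph{variant} of the system has $n+O(1)$ vertices and edge intensities $(t+O(1/n))dW/n$, with everything else unchanged. All lemmas below hold for variants, with the same proofs.

\subsection{First moment}
The \emph{profile} $\mu_I$ of a vertex set $I$ gives to each type the number of its vertices in $I$, divided by $K$. Put $\varphi_I=(1-t)\psi+tW\mu_I$. A vertex of type $x$ outside $I$ is unblocked and has no neighbour in $I$ with probability $d^{-\varphi_I(x)}$. For a profile $\mu$ of mass $a$, let
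\[
\dfc(\mu)=|a-2|+(1-t)\int(\psi-2+\eps)\,\dd\mu+t\big(Q(\mu)-a^2\big)\;.
\]
All three terms are nonnegative. If $I$ is independent in $H_\omega$, we give $(\omega,I)$ the weight $P(\omega)\exp(ng(|I|/n-s))$. We call it \emph{good} if the following conditions hold, and \emph{bad} otherwise.
\begin{itemize}
\item[(G1)] $\dfc(\mu_I)\le20\eta$.
\item[(G2)] $\frac1n\sum_vd^{-\varphi_I(x_v)}\ge d^{-2.01}$.
\item[(G3)] For each $B\subseteq I$ with $|B|\le10r$, at most $5\eta K$ vertices of $H_\omega-I$ have no neighbour in $I\setminus B$.
\end{itemize}
By~\eqref{eq:pot} with $h=\sqrt\eta$, condition (G1) implies
\begin{equation}\label{eq:potI}
tW\mu_I\ge2t-C\sqrt\eta\;.
\end{equation}

\begin{lemma}\label{lem:moment}
For large $n$, the expected total weight of the bad $(\omega,I)$ is at most $Z_0e^{-\eta Ln}$. The expected sum of the products of weights, over all good $(\omega,I)$ and $(\omega',I')$ with $\rho K\le|I\cap I'|\le(2-\rho)K$, is at most $Z_0^2e^{-\eta Ln}$.
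\end{lemma}
\begin{proof}
Condition on the types. There are polynomially many profiles, so we may treat each separately. We measure exponents in units of $Ln$. Note that $g(z)\le\ell(z-|z|/5+\delta)$. By~\eqref{eq:binom}, the expected weight of the sets with profile $\mu$ and mass $a$ has exponent at most
\begin{equation}\label{eq:exponent}
a+(a-2)-\tfrac15|a-2|+4\eps-(1-t)\!\int\!\psi\,\dd\mu-\tfrac t2Q(\mu)\le-2(1-t)+6\eps-\tfrac16\dfc(\mu)\;.
\end{equation}
This disposes of the sets that violate (G1). Assume (G1) from now on.

Whether (G2) holds depends only on the profile. If it fails, then the number of sets with profile $\mu$ is at most
\[
d^{K\int\varphi_I\,\dd\mu}\cdot\frac{(nd^{-2.01})^{|I|}}{|I|!}\le\exp\big((0.99a+C\eta)Ln\big)\;,
\]
because $\int\varphi_I\,\dd\mu\le2a+C\eta$. This lowers the exponent~\eqref{eq:exponent} by at least $0.01$.

If (G3) fails, choose $B$ in at most $2^{|I|}$ ways, and choose $\lceil5\eta K\rceil$ witnesses. By~\eqref{eq:potI} we have $\varphi_{I\setminus B}\ge1.8$. So the exponent changes by at most $2\eps+5\eta-1.8\cdot5\eta$. This proves the first assertion.

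For the second, let $I\cap I'$ have profile $\mu'$ of mass $\beta$. We compare with the sum of the exponents~\eqref{eq:exponent} of $I$ and $I'$. The common vertices are chosen only once, and the pairs inside them are tested only once. The second condition in~\eqref{eq:field} shows that sharing their traps gains at most a factor $e$ per vertex. So the exponent is at most $-4(1-t)+C\eps-\beta+\frac t2Q(\mu')$. By (G1) and~\eqref{eq:potI},
\[
tQ(\mu')=tQ(\mu)-tQ(\mu-\mu',\mu)-tQ(\mu',\mu-\mu')\le2t\beta+C\sqrt\eta-tw\beta(a-\beta)\;.
\]
Thus the exponent is at most $-4(1-t)+C\sqrt\eta-w\beta(a-\beta)/3$. This suffices, since $\beta(a-\beta)\ge\rho/2$.
\end{proof}

Adding edges or traps can only decrease the two sums in the lemma. We call a state \emph{good} if all peaks that generate its cluster are good. The other non-dummy states have exponentially small total probability.

\subsection{Following a cluster}
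Let $(\omega,\gamma)$ be good and let $I$ generate $\gamma$. Let $H'$ arise from $H_\omega$ by adding or deleting at most $\sqrt n$ edges and vertices, where a vertex comes with its edges. Call an independent set $J$ of $H'$ \emph{near} if $|I\setminus J|\le9r$. Let $\opt(H')$ be the largest order of a near set, and let $\gamma[H']$ be the family of near sets of that order.

\begin{lemma}\label{lem:follow}
The family $\gamma[H']$ is a cluster of $H'$, generated by each of its members, also if $r$ is changed by $O(1)$. It does not depend on $I$, and $\gamma[H_\omega]=\gamma$. Distinct good clusters of $H_\omega$ have distinct images. The set $F'=F(\gamma[H'])$ satisfies
\begin{equation}\label{eq:backbone}
|I\setminus F'|\le13\eta K\;,\qquad tW\mu_{F'}\ge2t-\rho\;,\qquad\varphi_{F'}\ge2-2\rho\;.
\end{equation}
\end{lemma}
\begin{proof}
By (G3), any independent set $J$ of $H'$ with $|I\setminus J|\le9.5r$ has $|J\setminus I|\le5\eta K+2\sqrt n$. If moreover $|J|\ge|I|-\sqrt n$, then $|I\setminus J|\le6\eta K$. We have $\opt(H')\ge|I|-\sqrt n$. So the radius $9r$ can be replaced by any number between $r/2$ and $9.5r$ without changing $\gamma[H']$. By the triangle inequality, the same radius $r$ around any member gives the same family. This proves the first two sentences. If two good clusters have the same image, then their generating peaks are within $r$ of each other. Hence these peaks have equal order and generate the same cluster.

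For~\eqref{eq:backbone} we use Hajnal's argument~\cite{Haj}. List $\gamma[H']$ as $J_1,J_2,\dots$, and let $X_i$ and $Y_i$ be the intersection and the union of the first $i$ sets. We show by induction that
\[
|X_i|+|Y_i|\ge2\opt(H')\qquad\text{and}\qquad|I\setminus X_i|\le13\eta K\;.
\]
The case $i=1$ is clear. The set $X_i\cup(J_{i+1}\cap Y_i)$ is independent and near, so its order is at most $|J_{i+1}|$. This means that $|X_i\setminus X_{i+1}|\le|Y_{i+1}\setminus Y_i|$, which gives the first inequality for $i+1$.

Next, $|I\setminus X_{i+1}|\le19\eta K$, and no vertex of $Y_{i+1}$ has a neighbour in $X_{i+1}$. So (G3) gives $|Y_{i+1}\setminus I|\le6\eta K$. Hence $|X_{i+1}|\ge|I|-7\eta K$ and $|X_{i+1}\setminus I|\le6\eta K$, which gives the second inequality. The rest of~\eqref{eq:backbone} follows from~\eqref{eq:potI}.
\end{proof}

Suppose that two systems differ in $j$ vertices, edges or traps. For fixed sets of active traps that agree on the common traps, the lemma maps the good states of either system injectively to states of the other. The map changes $\|\gamma\|$ by at most $j$. By Lemma~\ref{lem:moment}, the two values of $\log Z$ then differ by $O(j+A)$, except with exponentially small probability. Since always $|\log Z|=O(n)$ for large $n$, we obtain three facts.
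\begin{itemize}
\item Changing $n$ by one and $t,s$ by $O(1/n)$ changes $\Phi_n(t,s)$ by $O(A)$. So does passing to a variant.
\item By the Efron--Stein inequality with vertex exposure, $\Exp|\log Z-\Phi_n|=o(n)$.
\item Deleting a fixed number of vertices increases $Z$ at most by a factor $e^{O(A)}$ that does not depend on this number, except with exponentially small probability. This is because $g$ is increasing.
\end{itemize}
For bounded $j$, the states that are not good, or have an image that is not good, have exponentially small probability, apart from the dummy. On the remaining states, the maps in the two directions are inverse to each other. We use them to identify the clusters of the two systems.

\subsection{Distant vertices act additively}
\begin{lemma}\label{lem:add}
Fix $j$, and let $u_1,\dots,u_j$ be independent uniformly random vertices. With probability $1-o(1)$, either the state is the dummy, or
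\begin{equation}\label{eq:add}
\opt(H_\omega-D)=\|\gamma\|-|D\cap F|\qquad\text{for all }D\subseteq\{u_1,\dots,u_j\}\;.
\end{equation}
\end{lemma}
\begin{proof}
For a good state, call a path $v_1\dots v_{2k}$ in $H_\omega$ \emph{alternating} if there are near sets $J_0,J_1$, both of order at least $\|\gamma\|-j$, that contain its even and its odd vertices, respectively. We first show that a given vertex starts an alternating path with probability at most
\begin{equation}\label{eq:path}
e^{O(A)}\ell^{2j}d^{-k/2}+o(1)\;.
\end{equation}

Fix the vertices of the path and delete them. Let $(\omega',\gamma')$ be the resulting state, which we may assume to be good. An independent set contains at most $k$ vertices of the path, so $0\le\|\gamma\|-\|\gamma'\|\le k$. Thus the probability of $(\omega,\gamma)$ is at most $e^{O(A)}d^{6k/5}$ times that of $(\omega',\gamma')$ in the smaller system, times the probability that no trap on the path is active. The last factor has mean at most $d^{-2k(1-t)(2-\eps)}$.

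Let $D_0$ and $D_1$ be the neighbourhoods, outside the path, of its even and its odd vertices. The set $J_i$ shows that deleting $D_i$ lowers the optimum of $\gamma'$ by at most $k+j$. Given the smaller system, its state and all types, $D_0$ and $D_1$ are independent Poisson samples. Delete the points of $D_i$ one at a time, letting them arrive at a constant rate during a unit of time. Each point that falls into the currently frozen set lowers the optimum by one. By~\eqref{eq:backbone}, this happens at rate at least $k(2t-\rho)\ell$, as long as at most $\sqrt n$ points have arrived. By Markov's inequality for $\ell^{-\text{loss}}$, the loss is at most $k+j$ with probability at most $\ell^{k+j}e^{2k}d^{-k(2t-\rho)}+o(1)$.

The expected number of paths is at most $(Md)^{2k}$. The edges of the path, its traps, $D_0$ and $D_1$ are independent. In the product of our bounds, the exponent of $d$ is at most $(2+\frac65-4+4\rho)k$. This proves~\eqref{eq:path}.

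Take $k$ large. We may then assume that no $u_i$ starts an alternating path, that the $u_i$ are at distance more than $4k$ from each other, and that their $2k$-neighbourhoods have at most $\sqrt n$ vertices in total. Fix $I\in\gamma$. If $J$ is near and $|J|\ge|I|-j$, then the component of $u_i$ in $H_\omega[I\triangle J]$ lies within distance $2k-2$ of $u_i$. Note that exchanging $I$ and $J$ on a component preserves independence.

For each $u\in(D\cap I)\setminus F$, choose $J\in\gamma$ that avoids $u$, and let $B_u$ be the component of $u$. The near sets $I\triangle B_u$ and $J\triangle B_u$ have total order $2|I|$, so both have order $|I|$. Perform all these exchanges in $I$, and then delete $D\cap F$. This proves ``$\ge$'' in~\eqref{eq:add}.

Conversely, let $J\in\gamma[H_\omega-D]$. For $u\in D\cap F$, let $B_u$ be the component of $u$. The near set $I\triangle B_u$ avoids a frozen vertex, so $|I\cap B_u|>|J\cap B_u|$. Performing all these exchanges in $J$ gives a near set of order at least $|J|+|D\cap F|$. This proves ``$\le$''.
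\end{proof}

\section{Tools for the proof of Theorem~\ref{thm:main}: the cavity step}
Throughout this section we assume that
\begin{equation}\label{eq:H}
\frac{\Phi_n(t,s)}n\ge\max\Big\{-\big(2(1-t)+\tfrac\eta2\big)L\;,\ -3(1-t)L+4\delta\ell\Big\}\;.
\end{equation}
Our goal is the following statement.

\begin{proposition}\label{prop:cavity}
There are $A$ and $n_0$ with the following property. Suppose that $n\ge n_0$, that $|sd/\ell-2|\le\eps/2$, and that~\eqref{eq:H} holds. Let $b,b'\in[0,2]$ with $b/n\le t$. Then $\Exp\alpha(G)\ge(s-2\delta)n$. Moreover, there is a $(\tilde t,\xi)$-solution with $|\tilde t-t|\le\delta$ and $|\cS-s|\le3\delta$ such that
\[
\Phi_{n+1}\big(t-\tfrac bn,s-\tfrac{b'}n\big)-\Phi_n(t,s)\le\Sigma+b\big(\tfrac12\cE-\cX\big)+b'\log\lambda+3\delta\ell\;.
\]
\end{proposition}

By~\eqref{eq:H} and the concentration of $\log Z$, the dummy state has probability $o(1)$. Put
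\[
\lambda=\exp g'(\la q_0\ra-s)\in[d^{1/2},d^{6/5}]\;,\qquad c=1-1/\lambda\;,\qquad m_u=\la\sigma_u\ra\;.
\]

Suppose that we add boundedly many traps and edges, and possibly a new vertex of bounded degree. The old vertices involved are chosen at random, with bounded density and depending only on the types. The new optimum is found by deleting the newly blocked vertices, one end of each new edge, and the neighbours of the new vertex if that vertex is used. So by Lemma~\ref{lem:add}, with probability $1-o(1)$ the change of $\|\gamma\|$ is the sum of the following terms:
\begin{equation}\label{eq:rules}
\begin{aligned}
-\sigma_u\quad&\text{for an active trap at }u,\\
-\sigma_u\sigma_{u'}\quad&\text{for an edge }uu',\\
\textstyle\prod_{u\in D}(1-\sigma_u)\quad&\text{for an unblocked vertex with neighbourhood }D.
\end{aligned}
\end{equation}
The new vertex is frozen exactly when its term is $1$. Blocking one more random vertex shows that $F$ changes in $o(n)$ places. With~\eqref{eq:thermal}, it follows that the weight of the cluster is multiplied by $(1+o(1))\lambda^{\text{change}}$. For fixed $A$ the ratio of weights is bounded, so the exceptional states remain negligible. Poisson numbers of additions are handled by truncation.

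\subsection{Two random states are far apart}
\begin{lemma}\label{lem:size}
With probability $1-o(1)$ we have $q_0\le s+2\delta$.
\end{lemma}
\begin{proof}
Let $p$ be the probability that $q_0>s+2\delta$, and fix $j$. Good states have $|F|\ge K$. So with probability at least $(\ell/d)^jp-o(1)$, the vertices $1,\dots,j$ are in addition all frozen.

In that case, Lemma~\ref{lem:add} shows that deleting them gives a cluster $\gamma'$ with $\|\gamma'\|=\|\gamma\|-j$. Then $I\setminus\{1,\dots,j\}\in\gamma'$ for $I\in\gamma$, so these vertices are unblocked and have no neighbour in $F(\gamma')$. Given a good state of the smaller system, this has probability at most $d^{-(2-2\rho)j}$. Since $g'=\ell/2$ in the relevant range, changing the measure costs at most $e^{O(A)}d^{j/2}$. Hence $p\le e^{O(A)}d^{-j/3}+o(1)$, and $j$ was arbitrary.
\end{proof}

\begin{lemma}\label{lem:far}
With probability $1-o(1)$, two independent states have $|F\cap F'|\le\rho K$.
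\end{lemma}
\begin{proof}
Let $\mathcal B$ be the event that both states are good, both have $q_0\le s+2\delta$, and $|F\cap F'|\ge(2-2\rho)K$. Let $p$ be its probability. By Lemmas~\ref{lem:moment}, \ref{lem:follow} and~\ref{lem:size}, $\mathcal B$ differs by an event of probability $o(1)$ from each of $\{|F\cap F'|>\rho K\}$ and $\{|F\cap F'|>K\}$. So we must show that $p=o(1)$. It also follows that adding one trap affects $\mathcal B$ only with probability $o(1)$.

Consider the traps on $F$ with marks at most $\rho$. Let $X$ be the sum of their marks, and let $Y$ be the number of them that are active in the second state. Given the first state and $\omega'$, at most one cluster $\gamma'$ makes $\mathcal B$ true, since the members of two such clusters would be within $C\rho K\le r$ of each other. Also $\sum_{\omega'}P(\omega')e^{-4Y}\le e^{-0.98X}$. As $g(2\delta)\le2.4\delta\ell$, we get $\la\mathbf 1_{\mathcal B}e^{0.98X-4Y}\ra\le e^{3\delta\ell n}/Z$. Using $z\le e^z$ and the concentration of $\log Z$, we deduce that
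\begin{equation}\label{eq:DV}
\tfrac1n\Exp\la\mathbf 1_{\mathcal B}(0.98X-4Y)\ra+p\big(\tfrac1n\Phi_n-3\delta\ell\big)\le o(1)\;.
\end{equation}

We evaluate the first term by the Mecke formula, that is, by adding a trap with mark $m\le\rho$ at a random vertex $u$. This multiplies $Z$ by a number in $[1-m,1+o(1)]$. For $X$, keep only the case in which the trap is inactive in both states. By~\eqref{eq:field}, $\int_{m\le\rho}m\,\dd\xi_x\ge(2-\eps)\ell-1/\rho$. Since $|F|\ge(2-\rho)K$, this gives
\[
\tfrac1n\Exp\la\mathbf 1_{\mathcal B}X\ra\ge(4-C\rho)(1-t)Lp-o(1)\;.
\]
To count in $Y$, the trap must be inactive in the first state and active in the second. By~\eqref{eq:rules}, this contributes at most $m(1-m)^{-2}\la\mathbf 1_{\mathcal B}\sigma_u\lambda^{-\sigma_u'}\ra+o(1)$. On $\mathcal B$ we have $\sum_u\sigma_u\lambda^{-\sigma'_u}\le4\rho K$. Therefore
\[
\tfrac1n\Exp\la\mathbf 1_{\mathcal B}Y\ra\le C\rho(1-t)Lp+o(1)\;.
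\]
Now~\eqref{eq:DV} and~\eqref{eq:H} give $p\,\delta\ell\le o(1)$.
\end{proof}

\subsection{Distant vertices freeze independently}
Let $\dot\sigma_u=\sigma_u-m_u$. For two states $\sigma^1,\sigma^2$ put $N=\frac1n\sum_u\dot\sigma^1_u\dot\sigma^2_u$, and let
\[
\Lambda^2=\la N^2\ra=n^{-2}\sum_{u,u'}\Cov(\sigma_u,\sigma_{u'})^2\;.
\]
Every function $f$ of the state satisfies
\begin{equation}\label{eq:covf}
\frac1n\sum_u\Cov(\sigma_u,f)^2=\la f^1f^2N\ra\le\Lambda\Var(f)\;.
\end{equation}

\begin{lemma}\label{lem:RS}
We have $\Exp\Lambda^2=o(1)$.
\end{lemma}
\begin{proof}
Add a vertex $v$ of random type $x$, and mark the enlarged system by $+$. The neighbourhood $D$ of $v$ is a Poisson sample with intensities $p_u=tdW(x,x_u)/n$. Let $P^\circ$ be the probability, given the traps of $v$, that none of them is active. Let $B=\prod_{u\in D}(1-\sigma_u)$. By~\eqref{eq:rules}, for a random old vertex $u$,
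\[
\Cov^+(\sigma_v,\sigma_u)=\frac{\lambda P^\circ\Cov(B,\sigma_u)}{(1+(\lambda-1)P^\circ\la B\ra)^2}+o(1)\;.
\]
By exchangeability and the identity in~\eqref{eq:covf},
\[
\Exp\Lambda_+^2\le\Exp\big[(\lambda P^\circ)^2\la B^1B^2N\ra\big]+o(1)\;.
\]
The mean of $B^1B^2$ over $D$ is $\exp(-\sum_up_u\sigma^1_u-\sum_up_u\sigma_u^2+Y)$, where $Y=\sum_up_u\sigma_u^1\sigma_u^2$. By~\eqref{eq:thermal}, the first two sums may be replaced by their averages. By~\eqref{eq:field} and~\eqref{eq:backbone}, the resulting factor in front of $\la e^YN\ra$ is at most $e\,d^{12/5}d^{-4+4\rho}+o(1)$. So it suffices to show that
\begin{equation}\label{eq:eY}
\la e^YN\ra\le d^{1.1}\Lambda^2+o(1)\;.
\end{equation}
Indeed, then $\Exp\Lambda_+^2\le\frac12\Exp\Lambda^2+o(1)$. Applying this to the variants with $n-j,\dots,n-1$ vertices gives $\Exp\Lambda^2\le2^{-j}+o(1)$ for every $j$.

Write $Y=\dot Y+Y_1+Y_2-\bar Y$, where
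\[
\dot Y=\sum_up_u\dot\sigma^1_u\dot\sigma_u^2\;,\qquad Y_i=\sum_up_um_u\sigma^i_u\;,\qquad\bar Y=\sum_up_um_u^2\;.
\]
These variables are bounded. By Lemma~\ref{lem:far}, each of $Y,Y_1,Y_2,\bar Y$ lies in $[0,M\rho\ell+o(1)]$ with probability $1-o(1)$. Since $p_u\le Md/n$, we have $\la\dot Y^2\ra\le(Md\Lambda)^2$, and the Cauchy--Schwarz inequality gives $\Var(Y_1)\le Md\bar Y\Lambda$. Therefore
\begin{align*}
\la(e^Y-e^{Y_1+Y_2-\bar Y})N\ra&\le d^{3M\rho}\la|\dot YN|\ra+o(1)\le Md^{1+3M\rho}\Lambda^2+o(1)\;,\\
\la e^{Y_1+Y_2-\bar Y}N\ra&\le\Lambda\Var(e^{Y_1})\le Md^{1+3M\rho}\bar Y\Lambda^2+o(1)\;.
\end{align*}
The second line uses~\eqref{eq:covf}. Adding the two lines proves~\eqref{eq:eY}.
\end{proof}

By~\eqref{eq:covf}, the lemma has two consequences. First, the values of $\sigma$ at boundedly many random vertices are independent under $\la\cdot\ra$, up to an error $o(1)$. Second, the additions in~\eqref{eq:rules} change the $m_u$ by $o(1)$ on average. By~\eqref{eq:thermal}, they also change $\la q_0\ra$ and $\lambda$ by $o(1)$.

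\subsection{Proof of Proposition~\ref{prop:cavity}}
Suppose that the proposition fails. Then it fails along a sequence with $A\to\infty$ in which $n$ grows so fast that all our terms $o(1)$ tend to zero. Let $\pi_x$ be the empirical distribution of $m_u$ over the vertices of type $x$. Passing to a subsequence, we may assume that $t,s,b,b'$ converge, and that $(\pi,\lambda,\la q_0\ra)$ converges in law, both for the system and for the variant used in Step~4. We show that the limit is almost surely a $(t,\xi)$-solution of size $\la q_0\ra\in[s-\delta,s+2\delta]$. Put $\zeta=(1-t)\xi+t\zeta[\pi]$.

\emph{Step 1: the equation.} By~\eqref{eq:rules} and Lemma~\ref{lem:RS}, a new vertex $v$ has
\[
m_v=\frac{\lambda P}{1+(\lambda-1)P}+o(1)\;,\qquad\text{where }P=P^\circ\prod_{u\in D}(1-m_u)\;.
\]
So given the old system and $x_v=x$, the law of $m_v$ is asymptotically $T_\lambda\zeta_x$.

Let $h(x,m)$ be continuous, and put
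\[
\bar h=\iint h(x,\cdot)\,\dd T_\lambda\zeta_x\,\dd\nu\;,\qquad Y=\frac1n\sum_uh(x_u,m_u)-\bar h\;.
\]
By exchangeability, $\Exp Y^2=\Exp[Y(h(x_v,m_v)-\bar h)]+o(1)$, where $v$ is the last vertex. Deleting $v$ changes $Y$ and $\bar h$ by $o(1)$. Conditioning on the system without $v$, we get $\Exp Y^2=o(1)$. Thus $\pi_x=T_\lambda\zeta_x$ in the limit.

\emph{Step 2: the ranges.} By~\eqref{eq:backbone} and Lemma~\ref{lem:far}, in the limit $\int m\,\dd\zeta_x\ge(2-2\rho)\ell$ and $\int m^2\,\dd\zeta_x\le1+M\rho\ell$. This gives the inequality in~\eqref{eq:SP}. Since $F\subseteq I$, condition (G2) and~\eqref{eq:thermal} give $\int U\,\dd\nu\ge\lambda d^{-2.01}$. On the other hand, $\int U\,\dd\nu\le6\ell/d$ by~\eqref{eq:mom} and (G1). Hence $\lambda<d^{6/5}$, which means that $\la q_0\ra\ge s-\delta$. The upper bound on $\la q_0\ra$ is Lemma~\ref{lem:size}. In particular, $\Exp\alpha(G)\ge(s-\delta-o(1))n$.

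\emph{Step 3: the size.} Call an edge $e$ of $H_\omega$ \emph{critical} if $\opt(H_\omega-e)>\|\gamma\|$. We claim that with probability $1-o(1)$, the number of critical edges is $\|\gamma\|-|F|+o(n)$.

Use Lemma~\ref{lem:add}, exchangeability and the Mecke formula. For all but $o(n)$ vertices $v$, identity~\eqref{eq:add} holds in $\gamma[H_\omega-v]$ for the neighbours of $v$. For all but $o(n)$ edges $e$, it holds in $\gamma[H_\omega-e]$ for the ends of $e$. We ignore the exceptions, the $o(n)$ edges that meet them, and multiple edges. Fix $I\in\gamma$.

Both ends of a critical edge $e$ are frozen in $\gamma[H_\omega-e]$. Deleting both therefore leaves an optimum of $\|\gamma\|-1$. So $I$ contains exactly one end of $e$.

Now let $v\in I$ have $k$ frozen neighbours in $\gamma[H_\omega-v]$. The set $I\setminus\{v\}$ shows that $\|\gamma\|-1\le\opt(H_\omega-v)-k$, so $k\le1$. If $k=0$, then $v\in F$ and no edge at $v$ is critical. If $k=1$, then $v\notin F$ and exactly one edge at $v$ is critical. This proves the claim.

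A newly added edge $uu'$ is critical when $\sigma_u\sigma_{u'}=1$ in the old state. In the new system, this has probability
\[
\frac{m_um_{u'}}{\lambda(1-cm_um_{u'})}+o(1)\;.
\]
Let $Y=\la q_0\ra-\cS(\pi,\lambda)$; adding an edge changes it by $o(1)$. By the claim, $Y$ equals the average number of critical edges divided by $n$, minus $t\cC$, up to $o(1)$. Multiply this identity by $Y$ and apply the Mecke formula to the sum over edges. We get $\Exp Y^2=o(1)$, as required.

\emph{Step 4: the increment.} Consider the variant with $n$ vertices and edge intensities $(t-b/n)dW/(n+1)$. The system with parameters $(n,t,s)$ arises from it by adding edges with intensities $(t+b)dW/(n(n+1))$. By~\eqref{eq:rules} and Lemma~\ref{lem:RS}, an edge $uu'$ multiplies $Z$ by $1-cm_um_{u'}+o(1)$. So $\Exp\log Z$ changes by $-\frac{t+b}2\Exp\cE+o(1)$.

The system with parameters $(n+1,t-b/n,s-b'/n)$ arises from the variant by three changes. We add traps with intensity $b\xi_{x_u}/n$ at each vertex $u$, which contributes $-b\cX$. We add one vertex, which contributes $\cV(\lambda,\zeta)$. Finally, we rescale the exponent of the weights, which contributes
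\[
(n+1)g\Big(\frac{nq_0}{n+1}-s+\frac{b'}n\Big)-ng(q_0-s)=g(q_0-s)+(b'-q_0)\log\lambda+o(1)\;.
\]
Altogether, the increment in the proposition converges to the expectation of
\[
\Sigma+b\big(\tfrac12\cE-\cX\big)+b'\log\lambda+g(\cS-s)
\]
over the limiting random solution. Some realisation is at least this expectation, and $g(\cS-s)\le2.4\delta\ell$. That realisation satisfies the conclusion for all late terms of our sequence, a contradiction.\qed

\section{Proof of Theorem~\ref{thm:main}}
Let $\underline\alpha$ and $\overline\alpha$ be the lower and the upper limit of $\Exp\alpha(\RG(n,\frac dnW))/n$. We show that some solution with $\Sigma\ge0$ has size $\overline\alpha$, and that every solution satisfying~\eqref{eq:star} has size at most $\underline\alpha$. With Lemma~\ref{lem:first}, this proves the theorem.

\subsection{Upper bound}
Let $\overline\alpha_i$ be the upper limit for $W_i$, so that $\overline\alpha_i\to\overline\alpha$. For large $i$, apply Proposition~\ref{prop:cavity} to $W_i$ with
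\[
\delta=1/i\;,\qquad t=1\;,\qquad s=\overline\alpha_i-12\delta\;,\qquad b=b'=0\;.
\]
This value of $s$ is allowed by Lemma~\ref{lem:first}. The field plays no role; we let each $\xi_x$ be an atom of mass $d$ at $2\ell/d$.

A maximum independent set is a peak. Hence $\limsup_n\Phi_n/n\ge g(12\delta)\ge6\delta\ell$, and the sequence $\Phi_n-5\delta\ell n$ is unbounded from above. Choose a large $n$ such that this sequence sets a positive record at $n+1$. Then $\Phi_{n+1}-\Phi_n\ge5\delta\ell$. Since the increments are bounded, we also have~\eqref{eq:H}.

The proposition now gives a $(\tilde t,\xi)$-solution for $W_i$ with $\tilde t\ge1-\delta$, $\Sigma\ge0$ and $|\cS-\overline\alpha_i|\le15\delta$. Let $i\to\infty$ and apply Lemma~\ref{lem:compact}. We obtain a solution for $W$ with $\Sigma\ge0$ and $\cS=\overline\alpha$.

\subsection{Lower bound}
Let $(\pi^*,\lambda^*)$ satisfy~\eqref{eq:star}, and use the notation of Section~\ref{sec:sol}. Fix $t^\circ\in(0,1)$ and put $\vartheta=\eta(1-t^\circ)L/100$. Let $\xi^i$ be the field obtained by averaging $\xi$ over the cells of $W_i$. By martingale convergence, $\xi^i_x\to\xi_x$ for almost all $x$.

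There is $\kappa\in(0,1)$ such that for all $t$, every $(t,\xi)$-solution for $W$ of size $s^*(t)$ satisfies
\[
\Sigma+(t+\kappa)\Theta\le R(0)-\kappa R'+\kappa\vartheta/2\;.
\]
Otherwise, take counterexamples with $\kappa\to0$. By Proposition~\ref{prop:compare} they have $\Theta>-R'+\vartheta/2$. Since $\Theta$ is bounded, they also have $\Sigma+t\Theta\to R(0)$. The limit given by Lemma~\ref{lem:compact} contradicts the equality case of that proposition.

By Lemma~\ref{lem:compact} again, the following holds for all large $i$ and all small $\delta\le\kappa\vartheta/\ell$. Whenever $|\tilde t-t|\le\delta$, every $(\tilde t,\xi^i)$-solution for $W_i$ with $|\cS-s^*(t)|\le3\delta$ satisfies
\begin{equation}\label{eq:robust}
\Sigma+(t+\kappa)\Theta\le R(0)-\kappa R'+\kappa\vartheta\;.
\end{equation}
We consider the system for $W_i$ and $\xi^i$, with $A$ from Proposition~\ref{prop:cavity}.

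At $t=0$ there are no edges, and the only peak is the set $I$ of unblocked vertices. Tilt $P(\omega)$ by $(\lambda^*)^{|I|}$. The normalising constant is a.a.s.\ $\exp(n\cV(\lambda^*,\xi^i)+o(n))$. Under the tilted product measure, $|I|/n$ concentrates at the mean $p_i$ of $\int T_{\lambda^*}\xi^i_x\,\dd\nu$. We have $p_i\to p^*$ and $|g(z)|\le2\ell|z|$. So for large $i$ and $n$,
\begin{equation}\label{eq:start}
\tfrac1n\Phi_n(0,p^*)\ge\cV(\lambda^*,\xi^i)-y^*p_i+g(p_i-p^*)-o(1)\ge R(0)-\kappa\vartheta\;.
\end{equation}

Let $n_1$ be any sufficiently large integer. For $n\ge n_1$ put
\[
t_n=(t^\circ+\kappa)\frac{n_1}n-\kappa\;,\qquad\Delta_n=nR(t_n)-\Phi_n\big(t_n,s^*(t_n)\big)\;,
\]
and let $n_2$ be the last $n$ with $t_n\ge0$. Then $\kappa n_2\le2n_1$ and $t_{n_2}=O(1/n_2)$. Since $R$ is affine, every increment of $nR(t_n)$ equals $R(0)-\kappa R'$. We prove by downward induction that
\begin{equation}\label{eq:ind}
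\Delta_n\le2\kappa\vartheta n_2+5\kappa\vartheta(n_2-n)\qquad\text{for }n_1\le n\le n_2\;.
\end{equation}
For $n=n_2$ this follows from~\eqref{eq:start}.

Suppose that~\eqref{eq:ind} holds for $n+1$. Its right-hand side is at most $14\vartheta n_1$, and $|\Delta_n-\Delta_{n+1}|=O(A)$. So by Lemma~\ref{lem:star},
\[
\tfrac1n\Phi_n\big(t_n,s^*(t_n)\big)\ge-(2+\eps)(1-t_n)L-15\vartheta\;.
\]
As $t_n\le t^\circ$, this implies~\eqref{eq:H}. Apply Proposition~\ref{prop:cavity} with $b=(t_n+\kappa)\frac n{n+1}$ and $b'=b\,\cC^*$. By~\eqref{eq:robust}, the increment of $\Phi$ from $n$ to $n+1$ is at most
\[
\Sigma+b\Theta+3\delta\ell\le R(0)-\kappa R'+5\kappa\vartheta\;.
\]
Thus $\Delta_n\le\Delta_{n+1}+5\kappa\vartheta$, which completes the induction.

In particular, \eqref{eq:H} holds at $n=n_1$, where $t_n=t^\circ$. By the first conclusion of Proposition~\ref{prop:cavity}, the random graph on $n_1$ vertices with kernel $t^\circ W_i$ has $\Exp\alpha\ge(s^*(t^\circ)-2\delta)n_1$. As $n_1$ was arbitrary,
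\[
\underline\alpha\ge s^*(t^\circ)-2\delta-d\,\|W-t^\circ W_i\|_1\;.
\]
Let $\delta\to0$, then $i\to\infty$, and finally $t^\circ\to1$. We obtain $\underline\alpha\ge\cS^*$.\qed

\section{Concluding remarks}
\subsection{Smaller degrees}
We did not estimate $d_0$. Apart from Lemma~\ref{lem:first}, the proof depends on $W$ only through $w$ and $M$. Some lower bound on $d$ should be necessary: for regular graphs of small degree, one step of replica symmetry breaking is believed not to suffice (see the discussion in~\cite{DSS}).

\subsection{Kernels with zeros}
The essential use of $W\ge w$ is the second part of Lemma~\ref{lem:moment}, which says that two large independent sets are either almost disjoint or almost equal. If $W$ vanishes between two parts of $\Omega$, then two such sets may agree on one part and differ on the other. It would be interesting to find the right formula for these kernels, and for unbounded ones.

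\end{document}
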